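\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bV}{\mathbb{V}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Pic}{Pic}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Smoothings of Fano threefolds]{Smoothings of Fano threefolds with non-isolated compound Du Val singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which Fano threefolds with compound Du Val singularities, isolated or not, are smoothable. Such a threefold $X$ is smoothable if and only if $H^1(T^1(X))=0$, or equivalently, $T^1(X)$ has degree at least $-1$ on every line in the singular locus. The Kuranishi space of $X$ is always irreducible, and it is smooth when $X$ is smoothable. Otherwise the general deformation of $X$ is an orbifold, singular along disjoint lines whose Coxeter numbers can be read from $X$.
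\end{abstract}

\maketitle

\section{Introduction}

This paper gives a necessary and sufficient condition for a complex Fano threefold with compound Du Val (cDV) singularities to be smoothable. The singularities need not be isolated. Two problems lead to this question.

\textit{1.} If a four-dimensional Mori fiber space over a curve has smooth general fiber, then its special fibers are smoothable Fano threefolds. These are often singular along curves.

\textit{2.} To study the moduli of Fano threefolds, one must know which singular threefolds are limits of smooth ones, and whether two families can share a limit. A canonical threefold is cDV outside a finite set, so the cDV case is the basic one.

Namikawa~\cite{Na97} proved that a Fano threefold with \emph{isolated} cDV singularities is unobstructed and smoothable. For extensions, still with isolated singularities, see~\cite{Mi01},~\cite{FL22},~\cite{Te26}. Tziolas developed an obstruction theory for non-isolated singularities. He showed~\cite[Theorem 12.5]{Tz10} that a proper reduced local complete intersection $X$ is formally smoothable if
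\begin{equation}\label{three}
T^1(X)\text{ is globally generated},\qquad H^1(T^1(X))=0,\qquad H^2(T_X)=0 .
\end{equation}
Several special classes of Fano threefolds with singular curves have been studied. Minagawa~\cite{Mi03} treated the image of one primitive crepant contraction of a smooth weak Fano threefold. Petracci~\cite{Pe20} found toric examples in which a line of $A_n$ singularities prevents smoothing. Corti, Hacking and Petracci~\cite{CHP24} gave a sufficient condition in the toric case. Kaloghiros, Liu, Petracci and Zhao~\cite{KLPZ26} proved that K-semistable Gorenstein canonical Fano threefolds of degree at least $22$ are smoothable, after showing that they have no singular lines.

We prove that for cDV Fano threefolds the middle condition in~(\ref{three}) is by itself necessary and sufficient, and that it amounts to one inequality for each singular line. A \emph{line} is a smooth rational curve $C$ with $-K_X\cdot C=1$. For a curve $C\subset \Sing X$, the sheaf $T^1(X)\otimes\sO_C$ is invertible, and we write $\tau(C)$ for its degree. The main results, valid for every Fano threefold $X$ with cDV singularities, are the following.
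\begin{enumerate}
\item (Theorem~\ref{main}) $X$ is smoothable if and only if $\tau(C)\geq -1$ for every line $C\subset\Sing X$. This is equivalent to $H^1(T^1(X))=0$, and also to $\mathrm{Ext}^2(\Omega_X,\sO_X)=0$.
\item (Theorem~\ref{structure}) The Kuranishi space of $X$ is irreducible. A general deformation of $X$ is singular only along disjoint lines, and along each of them it is locally the product of a Du Val singularity and a disc. The Coxeter numbers that occur are the integers $-\tau(C)$, for the lines $C\subset\Sing X$ with $\tau(C)\leq -2$.
\end{enumerate}
In particular, two different families of smooth Fano threefolds never share a cDV limit. We do not treat non-cDV points, and both statements fail for arbitrary Gorenstein canonical singularities. For example, $\bP(1,1,1,3)$ is not smoothable, and the cone over the del Pezzo surface of degree $6$ has two different smoothings.

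The sections are arranged as follows.

In section 3 we filter $T^1$ by the spectrum of the transversal singularities and bound the degrees of the graded pieces from below. The local input is Saito's theory of Hodge modules. Schnell and Yang~\cite{SY26} make a related global use of the same filtration.

In section 4 we identify the obstruction space with $H^1(T^1)$.

In section 5 we prove that a singular line with $\tau\leq-2$ survives in every deformation. We modify the threefold at one general point of the line so that $\tau$ becomes $-2$. The equations for a singular line then satisfy a quadratic relation, which makes half of them redundant. This relation is a cosection in the sense of Kiem and Li~\cite{KL13}.

In section 6 we describe the general deformation, by comparing the numbers of moduli of its crepant partial resolutions.

Section 7 contains the proofs of the main theorems, and section 8 contains examples, including an explicit criterion in the toric case.

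\section{Preliminaries}

\begin{enumerate}
\item We work over $\bC$. A threefold is cDV if each of its singular points has a Du Val hyperplane section. This is an open condition in families. Throughout, $X$ is a projective cDV threefold with $-K_X$ ample, and $\Def(X)$ is its Kuranishi space. We use the standard results of~\cite{KM98} freely.

\item For a threefold $Z$ with hypersurface singularities we put
\[
T^1(Z)=\mathcal{E}xt^1(\Omega_Z,\sO_Z),\quad \bT^i(Z)=\mathrm{Ext}^i(\Omega_Z,\sO_Z),\quad \chi_{\bT}(Z)=\sum(-1)^i\dim\bT^i(Z).
\]
For a compact irreducible curve $C\subset\Sing Z$ we put $L=T^1(Z)\otimes\sO_C$ and $\tau(C)=\deg L$. If $f$ is a local equation of $Z$ in $\bC^4$, then $1/f$ is a local frame of $L$.

\item Let $Z$ be cDV. Near a general point of a singular curve $C$, it is the product of a Du Val singularity and a disc. We denote the Coxeter number of this singularity by $h_C$. If $Z$ has this form at every point of $C$, we say that $Z$ is \emph{locally a product along $C$}. Recall that a family of Du Val singularities with constant Milnor number is locally trivial.

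\item Let $C\subset\Sing Z$ be a line, that is, $C\cong\bP^1$ and $K_Z\cdot C=-1$. We call $C$ \emph{obstructing} if $\tau(C)\leq-2$. The sheaf $N=(I_C/I_C^2)^*$ is locally free of rank $3$, and adjunction gives
\begin{equation}\label{degN}
\deg N=\tau(C)-1 .
\end{equation}
The Hessians of the local equations define a symmetric map $q\colon N\to L\otimes N^*$.

Let $\mathcal Z$ be a deformation of $Z$ over a disc with coordinate $t$. Its completion along $C$ is a divisor in a formal manifold $\mathcal A$, smooth of relative dimension $4$ over $\bC[[t]]$. To see this, cover $C$ by two affine lines $U_\pm$. Liftings of a coordinate $w$ and of a frame of $N^*$ give embeddings in $\mathrm{Spf}\,\sO(U_\pm)[[x,y,z,t]]$. The gluing lifts to the ambient spaces by formal smoothness, and with two charts there is no cocycle condition. The divisor is the zero locus of a section $F$ of a line bundle $\mathcal L$ with $\mathcal L|_C=L$.

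\item A \emph{crepant model} of $X$ is a projective birational morphism $\pi\colon Z\to X$ with $Z$ normal and $K_Z=\pi^*K_X$. If $H$ is a local Cartier divisor on $X$ with Du Val singularities, then $(X,H)$ and $(Z,\pi^*H)$ are plt by inversion of adjunction. So $\pi^*H$ is a normal surface with Du Val singularities. It follows that $Z$ is cDV, that the fibers of $\pi$ have dimension at most one, and that $\pi$ is finite on $\Sing Z$. By Kawamata--Viehweg vanishing, the anticanonical models of a deformation of $Z$ form a deformation of $X$.

The blow-up of $Z$ along a singular line is again a crepant model. It is normal because the blow-up of a Du Val point is normal, and it is crepant by adjunction.

\item A general member of $|-K_X|$ is a K3 surface with Du Val singularities~\cite{Re83}. By~\cite{Sh89} and~\cite[Theorem 1.1]{JR06}, the base locus of $|-K_X|$ is disjoint from $\Sing X$, unless $X\subset\bP(1^4,2,3)$ is the intersection of a sextic with a quadric in the first four variables. We call the latter threefolds \emph{special}. They deform to smooth sextic double solids. For them $T^1(X)$ is a quotient of $\sO(2)\oplus\sO(6)$, so $\tau(C)>0$ for every singular curve $C$.

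If $X$ is not special and $Z$ is a crepant model, then $|-K_Z|$ is free along $\Sing Z$. Hence every singular curve of anticanonical degree one is a line.
\end{enumerate}

\section{Positivity of $T^1$ along the singular curves.}

In this section $Z$ is an analytic cDV threefold, possibly only a germ along a compact irreducible curve $C\subset\Sing Z$. Let $\nu\colon\bar C\to C$ be the normalization and $g$ its genus.

Near a general point of $C$, any local equation of $Z$ can be written as $f=F_0(x,y,z)$ in suitable coordinates $(x,y,z,w)$. Here $F_0$ is a Du Val polynomial, of degree $1$ for weights whose sum is $1+1/h_C$. Let $m$ run through a monomial basis of the Jacobian algebra of $F_0$ and put $\alpha(m)=\deg m+1+1/h_C$. These numbers form the spectrum of $F_0$, and they satisfy $1<\alpha(m)<2$. A section of $T^1(Z)\otimes\omega_Z$ has a unique expression
\[
s=\sum_m a_m(w)\,m\,\frac{dx\,dy\,dz\,dw}{f^2}.
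\]
We say that $s$ has \emph{order at least $\alpha$} along $C$ if $a_m=0$ whenever $\alpha(m)<\alpha$. Its \emph{leading term} in order $\alpha$ is then
\[
\sum_{\alpha(m)=\alpha}a_m(w)\,dw\otimes v_m,\qquad v_m=\Big[\frac{m\,dx\,dy\,dz}{dF_0}\Big]\in H^2(\{F_0=1\},\bC).
\]
The $v_m$ in this sum form a basis of an eigenspace of the Milnor monodromy. For fixed $f$, these eigenspaces form a local system $\bV_\alpha$ outside finitely many points of $C$. Its monodromy preserves the definite Milnor lattice. So it has finite monodromy and a flat Hermitian norm.

These notions do not depend on the coordinates. The order is induced by the microlocal $V$-filtration $\widetilde V$ on $\sO_{\bC^4}$, and the leading term is given by the identification of its graded pieces with vanishing cohomology; see~\cite{SS85},~\cite[\S\S1.3, 2.2]{Sa16} and~\cite[Proposition 1.4]{JKSY22}. If $f$ is replaced by $uf$ for a unit $u$, we rescale $x,y,z$ by powers of $u$. The order is then unchanged, and
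\begin{equation}\label{scaling}
\text{the norm of the leading term is multiplied by } |u|^{2-\alpha}.
\end{equation}

\begin{lemma}\label{extension}
Let $f$ be an equation of $Z$ at an arbitrary point $p\in C$, and let $b$ be a branch of $C$ at $p$. Let $1<\alpha<2$. Every square integrable holomorphic $1$-form on $b-p$ with values in $\bV_\alpha$ is the leading term of a section of $T^1(Z)\otimes\omega_Z$ near $p$. This section can be chosen to have order greater than $\alpha$ along all other branches of $\Sing Z$.
\end{lemma}

\begin{proof}
Let $(\mathcal M,F_\bullet)$ be the $e^{-2\pi i\alpha}$-eigenmodule of the mixed Hodge module of vanishing cycles of $f$. With the indexing of~\cite[(5)]{Sa16},
\[
\mathrm{Gr}^F_j\mathcal M=\mathrm{Gr}^{\alpha-1+j}_{\widetilde V}\sO_{\bC^4}.
\]
The singularities of $Z$ are rational, so the minimal exponent of $f$ exceeds $1$~\cite{Sa93}. Hence $F_0\mathcal M=0$ and $F_1\mathcal M=\mathrm{Gr}^\alpha_{\widetilde V}\sO_{\bC^4}$.

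Away from $p$, the module $\mathcal M$ is pure of a single weight $k$. By the decomposition by strict support~\cite{Sa88}, the filtered module $\mathrm{Gr}^W_k\mathcal M$ is a direct sum. One summand is supported at $p$. The others are the minimal extensions of the local systems $\bV_\alpha$, one for each branch.

The lowest Hodge piece of such a minimal extension, tensored with $\omega_{\bC^4}$, is the direct image of $\omega\otimes\mathcal V^{>-1}$ from the normalized branch~\cite[\S\S3.2, 5.3]{Sa88}. Here $\mathcal V^{>-1}$ is the Deligne extension of $\bV_\alpha$ with exponents in $(-1,0]$. This is the sheaf of square integrable forms.

Take the given form on $b$ and zero on the other branches. Lift this element first to $\omega_{\bC^4}\otimes F_1W_k\mathcal M$ and then to a section $\eta$ of $\omega_{\bC^4}\otimes\widetilde V^\alpha\sO_{\bC^4}$. Then $\eta/f^2$ has the required properties.
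\end{proof}

Let $\mathcal T_\alpha\subset T^1(Z)\otimes\omega_Z$ be the subsheaf of sections of order at least $\alpha$ along every singular curve. It is coherent, being locally the saturation of the image of $\widetilde V^\alpha$. Put $\mathcal G_\alpha=\mathcal T_\alpha/\mathcal T_{>\alpha}$. Outside a finite set, $\mathcal G_\alpha$ is a vector bundle on $C$. The square integrable leading terms extend it to a vector bundle $\mathcal E_{C,\alpha}$ on $\bar C$, which does not depend on $f$ by~(\ref{scaling}). Lemma~\ref{extension} says that
\begin{equation}\label{inclusion}
\nu_*\mathcal E_{C,\alpha}\subset\mathcal G_\alpha .
\end{equation}

\begin{lemma}\label{degree}
If $M$ is a line bundle on $\bar C$ and $\theta\colon\mathcal E_{C,\alpha}\to M$ is nonzero, then
\[
\deg M\geq 2g-2+(2-\alpha)\tau(C).
\]
\end{lemma}

\begin{proof}
Choose locally an equation $f$, a coordinate $w$ on $\bar C$ and a frame of $M$. Then $\theta$ becomes a holomorphic section of the unitary flat bundle $\bV_\alpha^*$ on a punctured disc. The bundle $\mathcal E_{C,\alpha}$ has a basis of forms $w^{\epsilon}v\,dw$, with $v$ flat and $-1<\epsilon\leq0$. So $\|\theta\|$ is bounded, and $\log\|\theta\|$ is subharmonic on the whole disc. By~(\ref{scaling}), these functions define a singular metric of semipositive curvature on the $\mathbb Q$-line bundle $M\otimes\omega_{\bar C}^{-1}\otimes L^{\alpha-2}$. Its degree is therefore nonnegative.
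\end{proof}

\begin{corollary}\label{bounds}
\begin{enumerate}
\item $\tau(C)\geq h_C(2g-2-K_Z\cdot C)$, with equality if $Z$ is locally a product along $C$.
\item If $C$ is a line with $\tau(C)<0$, then $\ker q$ has no line subbundle of positive degree.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), take $\alpha=1+1/h_C$. Restriction to $C$ and~(\ref{inclusion}) give a nonzero map $\mathcal E_{C,\alpha}\to\nu^*(L\otimes\omega_Z)$, and Lemma~\ref{degree} gives the inequality. If $Z$ is locally a product, this map is an isomorphism of line bundles. The metric in the proof of the lemma is then smooth and flat, so equality holds.

For (2), let $P\subset\ker q$ be a line subbundle. Differentiation along $P$ kills the Jacobian ideal on $C$. It therefore defines a nonzero map
\[
I_C\,T^1(Z)\otimes\omega_Z\to L\otimes\omega_Z\otimes P^* .
\]
Let $\alpha>1+1/h_C$ be the largest number such that this map is nonzero on $\mathcal T_\alpha$. Then $\alpha<2$, and we get a nonzero map from $\mathcal E_{C,\alpha}$. By Lemma~\ref{degree},
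\[
\tau(C)-1-\deg P\geq-2+(2-\alpha)\tau(C).
\]
Thus $\deg P\leq1+(\alpha-1)\tau(C)<1$.
\end{proof}

\begin{corollary}\label{vanishing}
Suppose that $Z$ is projective, and that $K_Z\cdot C<0$ and $\tau(C)\geq K_Z\cdot C$ for every singular curve $C$. Then $H^1(T^1(Z))=0$.
\end{corollary}

\begin{proof}
The sheaf $\mathcal T_2$ and the quotients $\mathcal G_\alpha/\bigoplus_C\nu_*\mathcal E_{C,\alpha}$ have finite support. So it is enough to show that $H^1(\mathcal E_{C,\alpha}\otimes\nu^*\omega_Z^{-1})=0$. Otherwise Serre duality gives a nonzero map $\mathcal E_{C,\alpha}\to\omega_{\bar C}\otimes\nu^*\omega_Z$, and Lemma~\ref{degree} gives $K_Z\cdot C\geq(2-\alpha)\tau(C)$. Since $0<2-\alpha<1$, this contradicts the hypothesis.
\end{proof}

\section{The obstruction space.}

Let $\pi\colon Z\to X$ be a crepant model and $\Omega_Z^{[1]}=\Omega_Z^{**}$. For $Z=X$ the next lemma is contained in~\cite[Proposition 4.3]{GKP14}. Restricting to an anticanonical surface is Namikawa's method~\cite{Na97}.

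\begin{lemma}\label{nakano}
$H^i(\Omega_Z^{[1]}\otimes\omega_Z)=0$ for $i=0,1$.
\end{lemma}

\begin{proof}
Let $S\in|-K_Z|$ be general. By section 2, it is a K3 surface with Du Val singularities. The sheaf $\Omega_Z^{[1]}|_S$ is torsion free. On the smooth locus of $S$ it is an extension of $\Omega_S$ by $\sO_S(-S)$, so it has no sections. Let $\mu\colon W\to Z$ be a resolution. Then $\mu_*\Omega_W=\Omega_Z^{[1]}$ by~\cite{GKKP11}, and $H^1(\sO_W)=H^2(\sO_W)=0$. In particular $H^0(\Omega_Z^{[1]})=0$. It remains to show that $H^1(\Omega_Z^{[1]})\to H^1(\Omega_Z^{[1]}|_S)$ is injective.

By the Leray sequence, $H^1(\Omega_Z^{[1]})$ is a subspace of $H^1(\Omega_W)=\Pic(W)\otimes\bC$. Its elements have degree zero on the curves contracted by $\mu$. As $Z$ is klt, they lie in $\Pic(Z)\otimes\bC$. So it suffices to prove that a Cartier divisor $D$ with $D|_S\equiv0$ is numerically trivial.

Let $G\in|-mK_Z|$ be general, $m\gg0$. Then $D^2G=DG^2=0$, so $D|_G\equiv0$ by the Hodge index theorem. Since $H^1(\sO_G)=0$, the class $D|_G$ is torsion. The restriction $\mathrm{Cl}(X)\to\mathrm{Cl}(\pi(G))$ to a general very ample divisor is injective~\cite{RS06}. Hence $D$ is $\mathbb Q$-linearly equivalent to a combination of $\pi$-exceptional divisors. Each of these lies over a curve of $X$, so it meets $G$ in curves contracted by $\pi$. The intersection form on these curves is negative definite, and so the combination is zero.
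\end{proof}

\begin{proposition}\label{obstruction}
$\bT^3(Z)=0$ and $\bT^2(Z)\cong H^1(T^1(Z))$. If $X$ is not special or $Z=X$, then this space vanishes if and only if $Z$ has no obstructing line.
\end{proposition}

\begin{proof}
By Serre duality and Lemma~\ref{nakano}, $H^3(T_Z)=0$ and $\mathrm{Ext}^2(\Omega_Z^{[1]},\sO_Z)=0$. The local to global spectral sequence gives $\bT^3(Z)=0$ and an exact sequence
\[
H^2(T_Z)\to\bT^2(Z)\to H^1(T^1(Z))\to0 .
\]
The first map factors through $\mathrm{Ext}^2(\Omega_Z^{[1]},\sO_Z)$, so it is zero.

If $C$ is an obstructing line, then $H^1(T^1(Z))$ surjects onto $H^1(L)\neq0$. Suppose that there is no such line. Then $\tau(C)\geq-1$ for singular lines. For all other singular curves $\tau(C)\geq0$, by Corollary~\ref{bounds}(1) and item (6) of section 2. Now apply Corollary~\ref{vanishing}.
\end{proof}

\section{Persistence of obstructing lines.}

\begin{proposition}\label{persistence}
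Let $Z$ be a projective cDV threefold, $C\subset Z$ an obstructing line, and $\mathcal Z$ a deformation of $Z$ over a disc. After a finite base change, $C$ extends to a family of lines contained in the singular loci of the fibers of $\mathcal Z$.
\end{proposition}

We first treat the case $\tau=-2$. The lemma allows arbitrary hypersurface singularities, because the reduction to this case may create a point that is not cDV.

\begin{lemma}\label{minus-two}
Let $Z$ be a germ of a threefold with hypersurface singularities along a line $C$ which is a component of $\Sing Z$. Suppose that $\tau(C)=-2$ and $h^0(\ker q)\leq1$. Let $\mathcal Z$ be a deformation of $Z$ over a disc. Then there are a nonconstant formal arc $t=t(r)$ and a lifting of $C$ over $\bC[[r]]$ along which the equation of $\mathcal Z$ and its relative differential vanish.
\end{lemma}

\begin{proof}
We use $\mathcal A$, $\mathcal L$, $F$ and the charts $U_\pm$ of section 2. By~(\ref{degN}), $H^0(N)$ and $V=H^1(N)$ have the same dimension $n$. Let $u_1,\ldots,u_n$ be coordinates on $H^0(N)$, and let $R=\bC[[u,t]]$, with maximal ideal $\mathfrak m$.

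\textbf{Step 1.} We write down equations for a singular line. In each chart, a lifting of $C$ over $R$ is a graph $(x,y,z)=\xi_\pm(w)$ with $\xi_\pm\equiv0$ modulo $\mathfrak m$. On the overlap, the graph of $\xi_-$ becomes a graph $\Psi(\xi_-)$ in the other chart. Modulo $t$ and terms of order two, $\Psi$ is the transition matrix of $N$. Represent $V$ by \v Cech $1$-cochains, and choose a complement of $H^0(N)$ in the $0$-cochains. Solving order by order, we find a pair $(\xi_+,\xi_-)$ whose component in $H^0(N)$ is $u$ and for which
\[
s=\xi_+-\Psi(\xi_-)\in\mathfrak m\otimes V .
\]

On the overlap, identify the graphs of $\xi_+$ and $\Psi(\xi_-)$ by means of the coordinate $w$. This glues the two graphs to an abstract curve $\mathcal C$ over $R$. The transition function of $\mathcal L$, restricted to the graph of $\xi_-$, defines a line bundle $\mathcal L_{\mathcal C}$ of degree $-2$. So $H^1(\mathcal L_{\mathcal C})\cong R$. If $F_+$ denotes $F$ in the first chart, Taylor's formula gives
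\[
F_+(\xi_+)-F_+(\Psi(\xi_-))=G\cdot s,\qquad G\equiv (\partial_xF_+,\partial_yF_+,\partial_zF_+)(\xi_+)\bmod s .
\]
The left side of the equality is a coboundary for $\mathcal L_{\mathcal C}$. Define $\sigma\in\mathfrak m\otimes V^*$ by $\sigma(v)=[G\cdot v]\in H^1(\mathcal L_{\mathcal C})$. In dual bases we obtain
\begin{equation}\label{isotropic}
\sigma_1s_1+\cdots+\sigma_ns_n=0 .
\end{equation}

Consider an arc $R\to\bC[[r]]$ that kills $s$ and $\sigma$. Since $s=0$, the graphs glue to a curve in $\mathcal A$, with normal bundle $\mathcal N$. The section $F$ vanishes on this curve because $\mathcal L$ has negative degree. Hence $dF$ is a section of $\mathcal L\otimes\mathcal N^*$. The module $H^1(\mathcal N)$ is generated by $V$, and $dF$ pairs to zero with it since $\sigma=0$. By Serre duality, $dF=0$. So we need an arc in the zero locus of $(s,\sigma)$ on which $t\neq0$.

\textbf{Step 2.} The ideal $(s,\sigma)$ is generated by $n$ elements. We may assume that $n\geq1$. The derivative of $\sigma$ with respect to $u$ at the origin is
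\[
q\colon H^0(N)\to H^0(L\otimes N^*)=V^* .
\]
By hypothesis it has rank at least $n-1$. We may therefore assume that $\sigma_1,\ldots,\sigma_{n-1}$ are part of a regular system of parameters of $R$. They generate a prime ideal $J$, and $\sigma_ns_n\in J$ by~(\ref{isotropic}). Write $\{\sigma_n,s_n\}=\{a,b\}$ with $a=\sum_{i<n}c_i\sigma_i\in J$. Then
\[
\sum_{i<n}\sigma_i(s_i+c_ib)=0 .
\]
The $\sigma_i$ with $i<n$ form a regular sequence, so $s_i+c_ib\in J$. Hence $(s,\sigma)=J+(b)$.

Since $\dim R=n+1$, the zero locus contains a nonconstant arc. If $t=0$ on this arc, it defines a deformation of $C$ inside $\Sing Z$. This deformation is trivial, because $C$ is a component of $\Sing Z$. Then $u=0$ on the arc too, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{persistence}]
Put $h=-\tau(C)\geq2$.

\textbf{Step 1.} We record the restrictions imposed by the generic type of $Z$ along $C$. Suppose that it is $D$ or $E$. Then $q$ has rank one generically, and hence everywhere, since $Z$ has only double points. So $(N/\ker q)^{2}\cong L$ and $h$ is even.

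The third derivatives of the equation define a cubic form on $\ker q$ with values in $L$. It is nonzero at each point, since $Z$ is cDV. In type $E$ it is a cube. It then defines a line subbundle $P\subset\ker q$ with $(\ker q/P)^3\cong L$. So $h=6k$ for some $k\geq1$, and by~(\ref{degN})
\begin{equation}\label{flag}
\deg(N/\ker q)=-3k,\qquad\deg(\ker q/P)=-2k,\qquad\deg P=-k-1 .
\end{equation}
No Du Val singularity other than $E_8$ deforms to $E_8$. So in type $E_8$ the threefold is locally a product along $C$, and $k=5$ by Corollary~\ref{bounds}(1).

\textbf{Step 2.} We modify $\mathcal Z$ at a general point $p\in C$. By versality, $\mathcal Z$ is given near $p$ by
\[
F=F_0(x,y,z)+\sum_m u_m(w,t)\,m=0,\qquad u_m(w,0)=0,
\]
where $w(p)=0$ and $m$ runs through a monomial basis of the Jacobian algebra. Choose $F_0$, the basis, and nonnegative integers $a,b,c$ with $a+b+c=h-2$ as follows.
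\[
\begin{array}{c|c|c|c}
 & F_0 & m\text{ divides} & (a,b,c)\\ \hline
A_n & xy+z^{n+1} & z^{n-1} & (0,\ h-2,\ 0)\\
D_n & x^2+y^2z+z^{n-1} & y\text{ or }z^{n-2} & (h/2-1,\ h/2-1,\ 0)\\
E_6 & x^2+y^3+z^4 & yz^2 & (3k-1,\ 2k-1,\ k)\\
E_7 & x^2+y^3+yz^3 & yz\text{ or }z^4 & (3k-1,\ 2k-1,\ k)\\
E_8 & x^2+y^3+z^5 & yz^3 & (14,\ 9,\ 5)
\end{array}
\]
For the weights $(a,b,c)$, every monomial of $F$ has weight at most $h-2$. Hence
\[
F'=w^{h-2}F(w^{-a}x',w^{-b}y',w^{-c}z',w,t)
\]
is holomorphic. In a small neighborhood of $C$, replace $\{F=0\}$ near $p$ by $\{F'=0\}$, gluing over $w\neq0$ by $(x',y',z')=(w^ax,w^by,w^cz)$. We obtain a germ $Z'$, singular along $C$, and a deformation $\mathcal Z'$ of it. The degrees of $N$ and $L$ both increase by $h-2$. So $C$ is a line on $Z'$, with $\deg L'=-2$ and $\deg N'=-3$.

We check that $h^0(\ker q')\leq1$. In type $E$, the flag in~(\ref{flag}) is the coordinate flag near $p$. Thus $N'$ has a flag whose three quotients have degree $-1$, and $H^0(N')=0$. In types $A$ and $D$, the equation of $Z'$ at $p$ is
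\[
xy+w^{h-2}z^{n+1}\qquad\text{or}\qquad x^2+y^2z+w^{h-2}z^{n-1}.
\]
So $Z'$ is cDV, and $\ker q'$ has no positive line subbundle by Corollary~\ref{bounds}(2). In type $A$ its rank is at most one. In type $D$ it has rank two and degree $-2$, since $(N'/\ker q')^2\cong L'$. In both cases $h^0(\ker q')\leq1$.

\textbf{Step 3.} Lemma~\ref{minus-two} gives a family of singular lines in $\mathcal Z'$ over $\bC[[r]]$. Away from $p$ it is also a family in $\mathcal Z$. Near $p$ its coordinates $x,y,z$ lie in $\bC[[w,r]][w^{-1}]$ and satisfy $\partial_xF=\partial_yF=\partial_zF=0$. By weighted homogeneity, the ring $\bC[x,y,z,u_m]/(\partial_xF,\partial_yF,\partial_zF)$ is finite over $\bC[u_m]$. So these coordinates are integral over $\bC[[w,r]]$, and therefore belong to it. The family thus extends over $p$ in $\mathcal Z$.

We have found a formal arc through $[C]$, with $t\neq0$, in the relative Hilbert scheme of the singular subschemes of the fibers. Hence there is also an analytic arc with these properties.
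\end{proof}

\section{The general deformation.}

Let $\mathfrak M$ be the moduli stack of cDV Fano threefolds and $\mathfrak N$ the stack of their crepant models. Both are algebraic and locally of finite type, since $H^2(\sO)=0$ for their members. Passing to the anticanonical model gives a representable morphism $\mathfrak N\to\mathfrak M$. Its fibers are countable, because a crepant model of $X$ is determined by a divisor class on a fixed resolution.

\begin{proposition}\label{general}
Let $X$ be a general member of an irreducible component $\mathfrak M_0$ of $\mathfrak M$. Then $\Sing X$ is a disjoint union of lines, possibly empty. Along each such line $C$, $X$ is locally a product and $\tau(C)=-h_C$.
\end{proposition}

\begin{proof}
A $\mathbb Q$-factorial terminalization of the geometric generic member spreads out. It gives a component $\mathfrak N_0$ of $\mathfrak N$ that dominates $\mathfrak M_0$. By~\cite[Main Theorem]{Mi01}, a $\mathbb Q$-factorial Gorenstein terminal weak Fano threefold is unobstructed and smoothable. So the general member of $\mathfrak N_0$ is smooth.

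Let $\pi\colon Y\to X$ be a very general member of $\mathfrak N_0$. The conclusions are constructible conditions, so it is enough to prove them for this $X$. It lies on no other component of $\mathfrak M$. It is not special, because special threefolds are singular and smoothable.

By Proposition~\ref{obstruction}, $\mathfrak N$ is smooth at $Y$ of dimension $-\chi_\bT(Y)$. At any crepant model $Z$ of $X$, its dimension is at least $-\chi_\bT(Z)$. Since $\dim_Z\mathfrak N\leq\dim\mathfrak M_0\leq\dim\mathfrak N_0$, we get
\begin{equation}\label{count}
\chi_\bT(Z)\geq\chi_\bT(Y).
\end{equation}

\textbf{Step 1.} Let $E$ be a $\pi$-exceptional prime divisor, $\tilde E\to E$ a resolution, and $\tilde E\to B\to\pi(E)$ the Stein factorization. We show that $B$ maps isomorphically onto a line. The idea that the other ruled surfaces disappear under deformation goes back to Wilson~\cite{Wi92}.

Suppose that $0\neq\gamma\in H^0(B,\omega_B\otimes\omega_X^{-1})$. Pull $\gamma$ back to $\tilde E$ and apply the Gysin map. This gives a class
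\[
\theta\in H^1(\Omega^2_Y\otimes\omega_Y^{-1})=H^1(T_Y).
\]
Over a small general disc $D\subset\pi(E)$, the threefold $Y$ is the product of $D$ with the minimal resolution of a Du Val point. There $E$ is a union of surfaces $E_i=\ell_i\times D$, where the $\ell_i$ are $(-2)$-curves. Trivialize $\omega_Y$ by a product volume form, and let $\gamma_i(w)\,dw$ be the branches of $\gamma$. Then $\theta$ restricts to $\sum\gamma_i\,c_1(E_i)\wedge dw$. Its image in $H^1(N_{\ell_j\times\{w\}/Y})\cong\bC$ is, up to a nonzero constant,
\[
\sum_i(E_i\cdot\ell_j)\,\gamma_i(w).
\]
The matrix $(E_i\cdot\ell_j)$ is negative definite. So for some $j$ and general $w$, the curve $\ell_j\times\{w\}$ does not deform in the direction $\theta$.

On the other hand, the Hilbert scheme of $Y$ is smooth of dimension one at this curve. As $Y$ is very general, this one-dimensional family spreads out over $\Def(Y)$. The relative Hilbert scheme is then smooth over $\Def(Y)$ at the curve, a contradiction.

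Hence $h^0(\omega_B\otimes\omega_X^{-1})=0$. By Riemann--Roch, $B$ is rational and has anticanonical degree one. This proves the claim. In particular, every singular curve $C$ of $X$ is a line. Moreover, the number of exceptional divisors over $C$ equals the Milnor number of the general transversal singularity.

\textbf{Step 2.} The cone $\overline{NE}(Y/X)$ is rational polyhedral and its extremal rays can be contracted. Let $\phi\colon Y\to Z$ be such a contraction. We show that its exceptional locus is a $\bP^1$-bundle over a line.

Suppose that $\phi$ is small, with exceptional curve $\Gamma$. As in~\cite{Fr86}, local cohomology gives an exact sequence
\[
0\to H^0(R^1\phi_*T_Y)\to H^0(T^1(Z))\to H^2_\Gamma(T_Y)\to0 .
\]
The last term is dual to $H^0(R^1\phi_*(\Omega_Y\otimes\omega_Y))$. This is nonzero, since $\omega_Y$ is trivial near $\Gamma$ and an ample class is nonzero on $\Gamma$. As $\phi_*T_Y=T_Z$, we get $\chi_\bT(Z)<\chi_\bT(Y)$, contrary to~(\ref{count}).

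So $\phi$ contracts a prime divisor $E$. By Step 1, its image is a line $B$ along which $Z$ is generically of type $A_1$. Both $Y$ and the blow-up of $B$ are crepant over $Z$ and extract only $E$, with $-E$ relatively ample. Hence they coincide, and $E\subset\bP(N)$ is the conic bundle defined by $q$.

Let $A$ be the formal ambient space of $Z$ along $B$, and $\tilde A$ its blow-up along $B$. Near $E$, the tangent complex $[T_{\tilde A}|_Y\to\phi^*\mathcal L(-2E)]$ of $Y$ injects into the pullback of the tangent complex $[T_A|_Z\to\mathcal L|_Z]$ of $Z$. The quotient is
\[
[\,\phi^*N/\sO_E(-1)\to\phi^*\mathcal L|_{2E}\,].
\]
Put $\tau=\tau(B)$. By~(\ref{degN}), $\chi(\sO_E(-1))=-\chi(\det N\otimes L^{-1})=0$. Since $R\phi_*\sO_Y=\sO_Z$, it follows that
\begin{align*}
\chi_\bT(Z)-\chi_\bT(Y)&=\chi(N)-\chi(L)-\chi(L\otimes N^*)\\
&=(\tau+2)-(\tau+1)-(2\tau+4)=-2\tau-3 .
\end{align*}
By~(\ref{count}), $\tau\leq-2$. But $\det q$ is a nonzero section of $L^3\otimes(\det N)^{-2}$, which has degree $\tau+2$. So $\det q$ has no zeros, and $E$ is a $\bP^1$-bundle.

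\textbf{Step 3.} Let $E_1,\ldots,E_n$ be the divisors belonging to the extremal rays. They are distinct, because the only curves of $E_i$ contracted by $\pi$ are its fibers. Exceptional divisors are linearly independent in $N^1(Y/X)$, and $\rho(Y/X)\leq n$. So the $E_i$ form a basis of $N^1(Y/X)$, and their fibers form a basis of $N_1(Y/X)$. Some combination of the $E_i$ is $\pi$-ample, and by the negativity lemma its coefficients are nonpositive. Therefore the exceptional locus of $\pi$ is $\bigcup E_i$, and $\Sing X$ is a union of lines.

Two of the $E_i$ cannot share a fiber. If two of them lay over different lines and met, their intersection would be a common fiber. As the fibers of $\pi$ are connected, the lines are disjoint.

Let $p$ be any point of a singular line $C$, and let $H$ be a general hyperplane section through $p$. Each $E_i$ over $C$ cuts out on $\pi^*H$ a smooth curve which is a Cartier divisor. So $\pi^*H$ is smooth along these curves, and it is the minimal resolution of $H$ at $p$. The Milnor number of $H$ at $p$ is thus the number of $E_i$ over $C$, which does not depend on $p$. Hence $X$ is locally a product along $C$, and $\tau(C)=-h_C$ by Corollary~\ref{bounds}(1).
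\end{proof}

\section{Smoothing criteria.}

\begin{theorem}\label{main}
Let $X$ be a Fano threefold with cDV singularities. The following are equivalent.
\begin{enumerate}
\item $X$ is smoothable.
\item $\mathrm{Ext}^2(\Omega_X,\sO_X)=0$.
\item $H^1(T^1(X))=0$.
\item $\deg(T^1(X)\otimes\sO_C)\geq-1$ for every line $C\subset\Sing X$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{structure}
Let $X$ be a Fano threefold with cDV singularities.
\begin{enumerate}
\item $\Def(X)$ is irreducible.
\item The singular locus of a general deformation $X_t$ is a disjoint union of lines, possibly empty, and $X_t$ is locally a product along each of them.
\item An integer $h$ is the Coxeter number of one of these lines if and only if $X$ has an obstructing line $C$ with $\tau(C)=-h$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{structure}]
A special threefold is smoothable and has no obstructing line. It is unobstructed by Proposition~\ref{obstruction}, so the theorem holds for it. Assume from now on that $X$ is not special.

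Starting from $X$, blow up an obstructing line as long as there is one. Each step gives a crepant model and extracts a new crepant divisor. So the process stops, at a model $Z$ with no obstructing line. By Proposition~\ref{obstruction}, $\Def(Z)$ is smooth.

Take any deformation of $X$ over a disc. By Proposition~\ref{persistence}, after a finite base change the first center extends to a family of singular lines. The equation has multiplicity two along this family, in every fiber. So blowing up the family gives a deformation of the first blow-up. Continuing in this way, we see that every arc in $\Def(X)$ comes, after a finite base change, from the irreducible germ $\Def(Z)$. This proves (1). Part (2) is Proposition~\ref{general}.

In a family of singular lines, the relative sheaf $T^1$ restricts to a line bundle on the family, so $\tau$ is constant. An obstructing line of $X$ extends to a singular line of $X_t$, by Proposition~\ref{persistence}. Conversely, a singular line of $X_t$ specializes to a singular curve of $X$ of degree one, which is a line. In this case the normalization of the surface swept out over the disc is a $\bP^1$-bundle, so again $\tau$ is preserved. Since $\tau=-h\leq-2$ for a singular line of $X_t$ with Coxeter number $h$, this proves (3).
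\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Conditions (2), (3) and (4) are equivalent by Proposition~\ref{obstruction}. Since $\Def(X)$ is irreducible, $X$ is smoothable exactly when its general deformation is smooth. By Theorem~\ref{structure}, this is equivalent to (4).
\end{proof}

\begin{corollary}
The smoothable cDV Fano threefolds form an open and closed substack of $\mathfrak M$, and this substack is smooth. Its connected components correspond bijectively to the deformation families of smooth Fano threefolds.
\end{corollary}

\begin{proof}
By Theorem~\ref{structure}(1), the irreducible components of $\mathfrak M$ are disjoint. Those that contain a smooth threefold are smooth, by Theorem~\ref{main}.
\end{proof}

\section{Examples}

\textbf{1.} Let $X$ be the toric Fano threefold defined by the face fan of a reflexive polytope. Suppose that no facet has an interior lattice point, so that $X$ is cDV. An edge $e$ of lattice length $n\geq2$ gives a curve $C$ of $A_{n-1}$ singularities. It is a line exactly when the dual edge has length one.

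A facet containing $e$ is of one of two kinds. It may be a trapezoid of height one with parallel sides of lengths $n$ and $m\geq0$, and then the local equation is $xy=z^nw^m$. Otherwise it is twice the standard triangle, with equation $x^2=yzw$, and we put $m=2$. Let $m_1,m_2$ be the numbers attached to the two facets through $e$.

Suppose that $C$ is a line. If $n=2$, then $\det q$ has $m_1+m_2$ zeros, so $\tau(C)+2=m_1+m_2$. If $n\geq3$, then $q$ has rank two everywhere, and $\deg\ker q=-1$ by~(\ref{degN}). The coefficient of $z^n$ is a section of $L\otimes(\ker q)^{-n}$ with $m_1+m_2$ zeros. In both cases $\tau(C)=m_1+m_2-n$. By Theorem~\ref{main}, \emph{$X$ is smoothable if and only if
\[
n\leq m_1+m_2+1
\]
for every edge of length $n\geq2$ whose dual edge has length one.}

The case $m_1=m_2=0$ is Petracci's obstruction~\cite{Pe20}. The inequality is the numerical form of the matching condition of~\cite{CHP24} at $e$. That condition is therefore also necessary in the cDV case.

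\textbf{2.} Let $a,b,c\geq0$ and $h=a+b+c-1$. Consider the $\bP^3$-bundle over $\bP^1$ whose fiber coordinates $u,x,y,z$ have classes $H$, $H-a\Phi$, $H-b\Phi$, $H-c\Phi$, where $\Phi$ is a fiber. For $X\in|3H-h\Phi|$, the class $-K_X=H+\Phi$ is ample. If $X$ is singular along $C=\{x=y=z=0\}$, then $C$ is a line with $\tau(C)=-h$.

\textbf{2.1.} Take $(a,b,c)=(1,1,0)$, and let $X$ be general among the members singular along $C$. Then $X$ is smooth elsewhere, and $q$ has rank at least two at every point, so $X$ is cDV. Since $\tau(C)=-1$, it is smoothable. But $H^0(L)=0$. So $T^1(X)$ is not globally generated, and the total space of every smoothing is singular along $C$.

\textbf{2.2.} Take $(a,b,c)=(1,1,1)$ and $X=\{xyu=wz^3\}$, where $w$ is a linear form on $\bP^1$. This is a toric cDV Fano threefold of degree $16$. It has type $A_2$ along $C$, with $m_1=1$ and $m_2=0$, so it is not locally a product there. Since $\tau(C)=-2$, it is not smoothable. In a general deformation, $C$ becomes a line of $A_1$ singularities.

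\textbf{2.3.} Take $(a,b,c)=(6,4,3)$ and $X=\{x^2u+y^3+xz^2=0\}$. Then $C$ is a line of $E_6$ singularities with $\tau(C)=-12$. The only Du Val singularity with Coxeter number $12$ in a deformation of $E_6$ is $E_6$ itself. So every small deformation of $X$ has a line of $E_6$ singularities.

\end{document}
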